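# The local structure of spaces of flat circle bundles

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the space of actions of a closed oriented surface group on the circle by orientation-preserving homeomorphisms, that is, the space of holonomies of flat topological circle bundles. It has been an open question whether this space is locally connected. We prove that it is an absolute neighbourhood retract, and hence locally contractible, near every action without an invariant probability measure. This settles the question for every non-zero Euler number. At actions with an invariant measure, all of Euler number zero, we leave it open.

The result follows from an implicit function theorem for the product of commutators in $\mathrm{Homeo}_+(S^1)$. A small defect in the surface relation is transported into an infinite tree of disjoint arcs, where it is removed in a way that depends continuously on all the data.

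Finally, we show that the space of actions with a given non-zero Euler number is dominated by a finite complex. In particular, its total integral homology is finitely generated.

**Contents.** 1. Introduction. 2. Defects. 3. Traps. 4. Absorption of defects. 5. The representation spaces. Appendix A. Conventions on circle homeomorphisms. Appendix B. Useful properties of circle actions and of retracts.

## 1. Introduction

Flat circle bundles over surfaces are basic examples in the theory of foliations, of characteristic classes and of group actions. In this paper, we determine the local topology of the space that they form, for every non-trivial circle bundle over a closed oriented surface.

A flat bundle can be viewed as a foliation transverse to the fibres, as a holonomy representation, or as a solution of one equation in the structure group. We work with the last description. Let $G=\mathrm{Homeo}_+(S^1)$, with the uniform topology, and let $\Gamma_g$ be the fundamental group of the closed oriented surface of genus $g\ge1$. Put
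$$
R\colon G^{2g}\to G,\qquad R(x)=[x_1,x_2]\cdots[x_{2g-1},x_{2g}],
$$
where $[a,b]=aba^{-1}b^{-1}$. Then
$$
\mathscr X=\mathrm{Hom}(\Gamma_g,G)=R^{-1}(\mathrm{id}).
$$
The Euler number splits $\mathscr X$ into open and closed subsets $\mathscr X_k$. By the work of Milnor and Wood [15, 18], these are non-empty exactly for $|k|\le 2g-2$.

If $G$ is replaced by $\mathrm{PSL}(2,\mathbb R)$, the representation space is a real algebraic set. It is then automatically locally contractible and of finite homotopy type, and its components were found by Goldman [7]. No such general principle is available for homeomorphisms.

Eisenbud, Hirsch and Neumann [5] determined the image of the lift of $R$ to the universal cover of $G$, and Calegari and Walker [2] developed methods for computing rotation numbers of words. Matsumoto [14] proved that the actions of maximal Euler number form a single semi-conjugacy class. Mann [10] proved the analogous rigidity for finite covers of Fuchsian actions, and Mann and Wolff [12] showed that there are no other rigid actions. The topology of the remaining components has stayed obscure. In particular, it has been open whether $\mathscr X$ is locally connected, and whether its components are path-connected; see the discussions in [11, 12].

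Our results concern the following class of actions.

**Definition.** A tuple $x\in G^{2g}$ is *elementary* if its entries preserve a common Borel probability measure on $S^1$, and *non-elementary* otherwise.

The non-elementary tuples form an open set, which contains $\mathscr X_k$ for every $k\neq0$. On this set, $R$ behaves like a submersion.

**Theorem A.** *Let $x^0\in G^{2g}$ be non-elementary. There are neighbourhoods $U$ of $x^0$ and $V$ of $\mathrm{id}$, and a continuous map $\Phi\colon U\times V\to G^{2g}$, such that*
$$
R\bigl(\Phi(x,e)\bigr)=e\,R(x),\qquad \Phi(x,\mathrm{id})=x .
$$

No regularity is assumed, and $x^0$ need not satisfy the surface relation. Taking $e=R(x)^{-1}$ corrects an approximate action to an exact one, continuously and without moving exact actions. This leads to our main result.

**Theorem B.** *For every $w\in G$, the non-elementary tuples in $R^{-1}(w)$ form an absolute neighbourhood retract (ANR). In particular, $\mathscr X$ is locally contractible at every non-elementary action. For $k\ne0$, the whole space $\mathscr X_k$ is an ANR, and its components are open and path-connected.*

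There is also a global consequence. All actions can be conjugated, simultaneously and continuously, into one compact set. Combined with Theorem B, this gives the following.

**Theorem C.** *For $k\neq0$, the space $\mathscr X_k$ is dominated by a finite CW complex. Hence it has finitely many components, each with finitely presented fundamental group, and $\bigoplus_i H_i(\mathscr X_k;\mathbb Z)$ is finitely generated.*

To prove Theorem A, we regard $e$ as holonomy concentrated at one point of the base, and call it a *defect*. A defect can be pushed along the leaves, at the price of changing the generators on the arcs through which it passes. We push it into a *trap*, a finite configuration of arcs which persists under perturbation and generates an infinite tree of disjoint arcs.

Pushing the defect down a single branch of this tree removes it for one given tuple. That construction is in general discontinuous in the tuple, since branches can bifurcate. We therefore split the defect at every node, with weights which vary continuously and send it only towards short arcs.

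Several ingredients have well-known antecedents. Removing a homeomorphism by infinite repetition on disjoint sets goes back to Anderson and Mather [1, 13]. Pushing holonomy out of the sectors of a branched surface underlies Li's construction of laminations [9]. Our traps come from resilient orbits, familiar since Sacksteder's work [17]. The conjugation to Lipschitz actions used for Theorem C is due to Deroin, Kleptsyn and Navas [3].

We do not settle the question for the whole of $\mathscr X_0$. Theorem 3.3 shows that the traps we need exist exactly for non-elementary tuples, so that local connectedness at elementary actions calls for a further idea.

## 2. Defects

Notation for words, arcs and supports is collected in Appendix A. In particular, $v[x]\in G$ is the value of a word $v$ on a tuple $x$. We spell the surface relator as $R=Y_1Y_2\cdots Y_{4g}$, where the $Y_i$ are letters. Every letter occurs in it exactly once.

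### 2.1. Corners, and relations between them

**Definition 2.1.** For $0\le i\le 4g$, $x\in G^{2g}$ and $u\in G$, the relator with **defect** $u$ at the **corner** $i$ is
$$
R_i(x,u)=(Y_1\cdots Y_i)[x]\;u\;(Y_{i+1}\cdots Y_{4g})[x].
$$

**Remark 2.2.** We have $R_0(x,u)=uR(x)$. The corners are those of the usual $4g$-gon. They are all glued to a single point of the surface, and the next proposition expresses this fact algebraically.

**Proposition 2.3.** *For any two corners $i,i'$, there are integers $m_j,n_j$ such that, for all $x$ and $u$,*
$$
R_i(x,u)=R_{i'}(x',u),\qquad\text{where } x'_j=u^{m_j}x_ju^{n_j}.
$$

*Proof.* Write $i\sim i'$ if the statement holds. Substitutions of the stated form can be composed and inverted, so $\sim$ is an equivalence relation.

Suppose that $Y_l=Y_k^{-1}$. Define $x'$ by $Y_k[x']=u\,Y_k[x]$, leaving the other generators unchanged. This is a substitution of the stated form. In $R_l(x',u)$, the $k$-th letter contributes a factor $u$ at the corner $k-1$. The $l$-th letter becomes $Y_l[x]u^{-1}$, and the factor $u^{-1}$ cancels the defect at the corner $l$. Thus $R_l(x',u)=R_{k-1}(x,u)$, and so $k-1\sim l$.

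Apply this to the commutator occupying the positions $r+1,\dots,r+4$, with $(k,l)$ equal to $(r+1,r+3)$, $(r+4,r+2)$, $(r+3,r+1)$ and $(r+2,r+4)$ in turn. We obtain
$$
r\sim r+3\sim r+2\sim r+1\sim r+4 .
$$
Hence all corners are equivalent. ∎

### 2.2. Moves

**Proposition/Definition 2.4.** *For every letter $y$, there is a continuous map*
$$
M_y\colon G^{2g}\times G\to G^{2g}\times G,\qquad (x,u)\mapsto(x',u'),
$$
*called the **move along** $y$, with the following properties.*

- (M1) *$u'R(x')=uR(x)$.*
- (M2) *$u'=fuf^{-1}$, where $f=u^{m}\,y[x]$ and the integer $m$ depends only on $y$.*
- (M3) *$x'_j=\alpha_jx_j\beta_j$, where $\alpha_j,\beta_j$ are words in $u,u'$ which depend only on $y$ and $j$.*

*In particular, $M_y(x,\mathrm{id})=(x,\mathrm{id})$.*

*Proof.* Let $y=Y_k$. Proposition 2.3 gives a tuple $x^*$ with $R_0(x,u)=R_k(x^*,u)$. Put $u'=y[x^*]\,u\,y[x^*]^{-1}$, so that $R_k(x^*,u)=R_{k-1}(x^*,u')$. A second application of Proposition 2.3 gives $x'$ with $R_{k-1}(x^*,u')=R_0(x',u')$.

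This proves (M1) and (M3). Since $y[x^*]=u^my[x]u^n$ for fixed integers $m,n$, we also obtain (M2). All the formulae are words in $x$ and $u$, and hence continuous. ∎

**Corollary 2.5.** *Suppose that $u$ is supported in a closed arc $K$, and that $K'=y[x](K)$ is disjoint from $K$. Then $u'$ is supported in $K'$.*

*Proof.* The map $u^m$ fixes $K'$ pointwise, so $f(K)=K'$ in (M2). ∎

For a word $v=y_n\cdots y_1$, we put $M_v=M_{y_n}\circ\cdots\circ M_{y_1}$. This map also satisfies (M1) and fixes every pair $(x,\mathrm{id})$. Its second component has the form
$$
u'=f_v\,u\,f_v^{-1},\qquad f_v=f_v(x,u)\text{ continuous},\qquad f_v(x,\mathrm{id})=v[x]. \tag{2.1}
$$

## 3. Traps

### 3.1. The definition

**Definition 3.1.** A **trap** for $x\in G^{2g}$ consists of closed arcs $J\subset I$, letters $y_1,\dots,y_n$ and an index $1\le m<n$, such that the arcs $L_i=(y_i\cdots y_1)[x](I)$ satisfy the following conditions.

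- (T1) The arcs $J,L_1,\dots,L_n$ are pairwise disjoint.
- (T2) The arcs $L_m$ and $L_n$ lie in the interior of $I$.

The trap is **exhaustive** if every orbit of the group generated by $x$ meets the interior of $J$.

**Remark 3.2.** Conditions (T1) and (T2) are open in $x$. The two words
$$
A=y_m\cdots y_1,\qquad B=y_n\cdots y_1
$$
play ping-pong on $I$. Condition (T1) asks for more than this: the *intermediate* images of $I$ must also be disjoint. This will prevent a moving defect from meeting the changes that it has left behind.

### 3.2. Existence

**Theorem 3.3.** *A tuple is non-elementary if and only if it has an exhaustive trap.*

*Proof.* We fix $x$ and omit it from the notation for words. Let $\Lambda$ be the group generated by $x$.

Suppose that $x$ has a trap and preserves a probability measure $\mu$. The arcs $A^k(J)$, $k\ge0$, are pairwise disjoint and have equal measure. Thus $\mu(J)=0$. The support of $\mu$ is then a non-empty invariant set missing the interior of $J$, and the trap is not exhaustive.

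Conversely, let $x$ be non-elementary. Then $\Lambda$ has no finite orbit. By Proposition B.1, it has a unique minimal set $\mathscr M$, which lies in the closure of every orbit. Call a word *active* if it has a fixed point but does not fix $\mathscr M$ pointwise. This property is preserved by inversion and conjugation.

**Lemma 3.4.** *There is an active word.*

*Proof of Lemma.* Suppose not. Let $\pi\colon S^1\to S^1$ be the collapsing map of Proposition B.1, and let $\bar\Lambda$ be the induced minimal group.

Suppose that the image $\bar f$ of some $f\in\Lambda$ fixes a point $t$. Then $f$ preserves $\pi^{-1}(t)$, which is a point or a closed arc, and so $f$ has a fixed point. By assumption, $f$ fixes $\mathscr M$ pointwise, and therefore $\bar f=\mathrm{id}$.

Thus $\bar\Lambda$ acts freely. By Hölder's theorem it is abelian, and hence it preserves a probability measure. This measure has no atoms, since an atom would give a finite orbit. The map $\pi$ is one-to-one over the complement of a countable set, so the measure lifts to a $\Lambda$-invariant one. This is a contradiction. ∎

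**Lemma 3.5.** *Let $\gamma=z_r\cdots z_1$ be an active word of minimal length, and let $p_0$ be any fixed point of $\gamma$. Then the points $p_j=(z_j\cdots z_1)(p_0)$, $0\le j<r$, are distinct.*

*Proof of Lemma.* Suppose that $p_i=p_j$ with $i<j<r$. A cyclic permutation of $\gamma$ then factors into two shorter words, both fixing $p_i$. Neither is active, so both fix $\mathscr M$ pointwise. Then so does $\gamma$, a contradiction. ∎

Fix such a word $\gamma$. Some component of $S^1\setminus\mathrm{Fix}(\gamma)$ meets $\mathscr M$. Let $p_0$ be its left endpoint. After replacing $\gamma$ by its inverse if necessary, we may assume that $\gamma$ moves every point of this component to the left. The forward iterates of these points converge to $p_0$, and so $p_0\in\mathscr M$.

By Lemma 3.5, we can choose $D_0=(p_0,p_0+\varepsilon)$ inside the component so small that the arcs
$$
D_j=(z_j\cdots z_1)(D_0),\qquad 0\le j<r,
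$$
have pairwise disjoint closures. With indices taken modulo $r$, we have $z_{j+1}(D_j)\subset D_{j+1}$. Put
$$
P=\{p_0,\dots,p_{r-1}\}\subset\mathscr M,\qquad D=D_0\cup\dots\cup D_{r-1}.
$$
The open set $D$ is disjoint from $P$ and meets $\mathscr M$. Hence it meets the orbit of $p_0$.

Choose a shortest word $y_s\cdots y_1$ which sends some point $q_0\in P$ into $D$, and put $q_i=(y_i\cdots y_1)(q_0)$. By minimality, the points $q_1,\dots,q_{s-1}$ are distinct and lie outside $P\cup D$. If $q_s\in D_k$, extend the sequence of letters indefinitely by
$$
y_{s+1}=z_{k+1},\qquad y_{s+2}=z_{k+2},\qquad\dots
$$

The return map $y_{s+r}\cdots y_{s+1}$ moves every point of $D_k$ to the left, towards $p_k$. Choose a closed arc $E_s\subset D_k$, with $q_s$ in its interior, which is disjoint from its image under this map. The arcs
$$
E_i=(y_i\cdots y_{s+1})(E_s),\qquad i\ge s,
$$
are then pairwise disjoint and lie in $D$. Those in $D_j$ converge to $p_j$. Consequently, the set $E=P\cup\bigcup_{i\ge s}E_i$ is compact, and it contains none of $q_1,\dots,q_{s-1}$.

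Now choose a closed arc $I$, with $q_0$ in its interior, and put $L_i=(y_i\cdots y_1)(I)$. Take $I$ so small that $L_s\subset E_s$, and that $L_1,\dots,L_{s-1}$ are disjoint from each other and from $E$. Then all the arcs $L_i$, $i\ge1$, are pairwise disjoint, and none contains $q_0$. A subsequence of them converges to $q_0$. We can therefore choose $m<n$ for which (T2) holds.

Finally, let $J\subset I$ be a closed arc, with $q_0$ in its interior, which misses $L_1,\dots,L_n$. This gives (T1). The trap is exhaustive because $q_0\in\mathscr M$. ∎

## 4. Absorption of defects

### 4.1. Defects supported in a trap

**Theorem 4.1.** *Fix the data of a trap, and let $U_0\subset G^{2g}$ be the open set of tuples for which they satisfy (T1) and (T2). There is a continuous map $\Psi\colon U_0\times G_J\to G^{2g}$ such that*
$$
R\bigl(\Psi(x,u)\bigr)=uR(x),\qquad \Psi(x,\mathrm{id})=x .
$$

*Proof.* Let $A,B$ be as in Remark 3.2, and put $C=y_n\cdots y_{m+1}$, so that $B=CA$. Let $\mathscr W$ be the free monoid on the two symbols $A,B$, and write $\|w\|$ for the number of symbols in $w\in\mathscr W$. For $x\in U_0$, put
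$$
K_w=w[x](J),\qquad K_{w,i}=(y_i\cdots y_1)[x](K_w),\qquad 0\le i\le n .
$$
Thus $K_{w,0}=K_w\subset I$, $K_{w,m}=K_{Aw}$ and $K_{w,n}=K_{Bw}$. These arcs are always formed with the *original* tuple $x$.

**Lemma 4.2.** *The family $\mathscr T(x)$, consisting of $J$ and the arcs $K_{w,i}$ with $w\in\mathscr W$ and $1\le i\le n$, is pairwise disjoint.*

*Proof of Lemma.* The arcs $J$, $A[x](I)$ and $B[x](I)$ are disjoint subsets of $I$. Given $w\ne w'$, cancel their common leftmost symbols. The remaining words either begin with different symbols, or exactly one of them is empty. In both cases $K_w\cap K_{w'}=\emptyset$.

It follows that $K_{w,i}\cap K_{w',i}=\emptyset$ for $w\neq w'$. Since $K_{w,i}\subset L_i$, the other cases follow from (T1). ∎

Let $H(x)\subset G$ be the group of homeomorphisms which preserve every arc of $\mathscr T(x)$ and fix every point outside their union. Call a tuple $\tilde x$ *admissible* if $\tilde x_j\in H(x)\,x_j\,H(x)$ for all $j$.

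**Lemma 4.3.** *Let $\tilde x$ be admissible, and let $\tilde u$ be supported in $K_{w,i}$, with $0\le i<n$. The move along $y_{i+1}$ takes $(\tilde x,\tilde u)$ to an admissible tuple and a defect supported in $K_{w,i+1}$. It multiplies the entries of $\tilde x$, on the left and on the right, by elements of $H(x)$ supported in $K_{w,i}\cup K_{w,i+1}$.*

*Proof of Lemma.* Both arcs belong to $\mathscr T(x)$, and they are disjoint. Since $y_{i+1}[\tilde x]\in H(x)\,y_{i+1}[x]\,H(x)$, this map sends the first arc onto the second. Now apply Corollary 2.5 and (M3). ∎

We next define the weights with which a defect is split. Put
$$
h_w(x)=\sum_{v\in\mathscr W}\left(\tfrac9{10}\right)^{\|v\|}|K_{vw}| .
$$
By Lemma 4.2, the arcs $K_{vw}$ with $\|v\|$ fixed have total length at most $1$. The series therefore converges uniformly, and $h_w$ is a continuous function on $U_0$ with $0<h_w\le10$. Separating the terms according to the rightmost symbol of $v$, we find
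$$
h_w=|K_w|+\tfrac9{10}\,(h_{Aw}+h_{Bw}). \tag{4.1}
$$
Define continuous functions on $U_0$ by
$$
\theta_w=\frac{h_{Aw}}{h_{Aw}+h_{Bw}},\qquad s_w=\max\{0,\min\{1,\,2-3\theta_w\}\}.
$$
Thus $s_w=0$ when $\theta_w\ge\frac23$, and $s_w=1$ when $\theta_w\le\frac13$.

For $(x,u)\in U_0\times G_J$, we now construct admissible tuples $x^{(k)}$ and defects $u_w$ supported in $K_w$, such that
$$
\Bigl(\prod_{\|w\|=k}u_w\Bigr)R\bigl(x^{(k)}\bigr)=uR(x). \tag{4.2}
$$
The factors in the product have disjoint supports, so their order is immaterial.

Start with $x^{(0)}=x$ and $u_\emptyset=u$. To pass from $k$ to $k+1$, treat the words $w$ with $\|w\|=k$ one at a time, in a fixed order. For each of them, perform three operations.

1. Apply $M_A$ to the current tuple and $u_w$. This gives a new current tuple and a defect $\bar u$ supported in $K_{Aw}$.
2. Using the affine coordinate on $I$, put
$$
u_{Aw}=(1-s_w)\,\mathrm{id}+s_w\,\bar u,\qquad \hat u=u_{Aw}^{-1}\,\bar u .
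$$
Both are homeomorphisms supported in $K_{Aw}$, and $\bar u=u_{Aw}\hat u$.
3. Apply $M_C$ to the current tuple and $\hat u$. This gives a new current tuple and a defect $u_{Bw}$ supported in $K_{Bw}$.

The claims about supports and admissibility follow from Lemma 4.3. At each move, the defect being moved can be written as the rightmost factor in the product of all current defects. Property (M1) then shows that this product, followed by $R$ of the current tuple, does not change. Hence (4.2) holds for $k+1$.

All objects constructed at a finite stage depend continuously on $(x,u)$. If $u_w=\mathrm{id}$, then the three operations leave the current tuple unchanged and give $u_{Aw}=u_{Bw}=\mathrm{id}$.

**Lemma 4.4.** *If $u_w\neq\mathrm{id}$, then $|K_w|\le h_w\le10\,(20/27)^{\|w\|}$.*

*Proof of Lemma.* We use induction on $\|w\|$; the case of the empty word is clear. If $u_{Aw}\ne\mathrm{id}$, then $u_w\ne\mathrm{id}$ and $s_w\ne0$. Hence $\theta_w<\frac23$, and (4.1) gives
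$$
h_{Aw}\le\tfrac23(h_{Aw}+h_{Bw})\le\tfrac23\cdot\tfrac{10}9\,h_w=\tfrac{20}{27}\,h_w .
$$
If $u_{Bw}\ne\mathrm{id}$, then $u_w\neq\mathrm{id}$ and $s_w\ne1$. Hence $\theta_w>\frac13$, and the same estimate holds for $h_{Bw}$. ∎

It remains to pass to the limit. Let $Z\subset U_0\times G_J$ be compact. The maps $(y_i\cdots y_1)[x]$, for $0\le i\le n$ and $(x,u)\in Z$, are equicontinuous. By Lemma 4.4, there are numbers $\varepsilon_k\to0$ such that, throughout $Z$,
$$
\|w\|\ge k\ \text{ and }\ u_w\ne\mathrm{id}\quad\Longrightarrow\quad |K_{w,i}|\le\varepsilon_k\quad(0\le i\le n). \tag{4.3}
$$

Collecting the factors supplied by (M3), write
$$
x_j^{(k)}=\alpha_j^{(k)}\,x_j\,\beta_j^{(k)},\qquad \alpha_j^{(k)},\beta_j^{(k)}\in H(x).
$$
These factors depend continuously on $(x,u)$. For $l\ge k$, Lemma 4.3 shows that $\alpha_j^{(l)}$ and $\alpha_j^{(k)}$ agree outside the arcs appearing in (4.3). Both maps preserve each of those arcs. Their distance is therefore at most $\varepsilon_k$. The same holds for their inverses, and likewise for the $\beta_j^{(k)}$.

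Thus $x^{(k)}$ converges in $G^{2g}$, uniformly on $Z$. Let $\Psi(x,u)$ be the limit. The map $\Psi$ is continuous on every compact subset of its metrisable domain, and is therefore continuous.

By (4.3), the product in (4.2) is within $\varepsilon_k$ of the identity. Passing to the limit gives $R(\Psi(x,u))=uR(x)$. If $u=\mathrm{id}$, then $x^{(k)}=x$ for every $k$. ∎

### 4.2. Arbitrary small defects

*Proof of Theorem A.* Choose an exhaustive trap for $x^0$ by Theorem 3.3, and let $\Psi$ be the map of Theorem 4.1. The open sets
$$
v[x^0]^{-1}(\operatorname{int}J),\qquad v\text{ a word},
$$
cover the circle. By Proposition B.2, there are closed arcs $Q_1,\dots,Q_N$ and words $v_1,\dots,v_N$ with $v_i[x^0](Q_i)\subset\operatorname{int}J$, together with a continuous factorisation
$$
e=e_N\cdots e_1,\qquad e_i\in G_{Q_i},
$$
of the homeomorphisms $e$ near the identity. All the factors are trivial when $e=\mathrm{id}$.

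Let $(x,u)\in G^{2g}\times G_{Q_i}$ be close to $(x^0,\mathrm{id})$, and put $(x',u')=M_{v_i}(x,u)$. Then $x'$ is close to $x^0$, so $x'\in U_0$. By (2.1), $u'$ is supported in $f_{v_i}(x,u)(Q_i)\subset J$. Hence
$$
\Psi_i=\Psi\circ M_{v_i}
$$
is defined and continuous near $(x^0,\mathrm{id})$ in $G^{2g}\times G_{Q_i}$. It satisfies
$$
R\bigl(\Psi_i(x,u)\bigr)=u'R(x')=uR(x),\qquad \Psi_i(x,\mathrm{id})=x .
$$

Put
$$
\Phi(x,e)=\Psi_N\bigl(\cdots\Psi_2(\Psi_1(x,e_1),e_2)\cdots,e_N\bigr).
$$
Each $\Psi_i$ sends $(x^0,\mathrm{id})$ to $x^0$, so this composite is defined and continuous on a neighbourhood $U\times V$ of $(x^0,\mathrm{id})$. It satisfies $\Phi(x,\mathrm{id})=x$ and $R(\Phi(x,e))=e_N\cdots e_1R(x)=eR(x)$. ∎

## 5. The representation spaces

### 5.1. Local retractions

**Proposition 5.1.** *The non-elementary tuples form an open subset of $G^{2g}$. It contains $\mathscr X_k$ for every $k\ne0$, and it contains $R^{-1}(w)$ whenever $w$ has no fixed point.*

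*Proof.* Suppose that elementary tuples converge to $x$. Any weak limit of their invariant measures is invariant under $x$. Thus the elementary tuples form a closed set.

Let $x$ preserve $\mu$. On the group of all lifts of homeomorphisms preserving $\mu$, the map
$$
\tilde f\longmapsto\int_{S^1}\bigl(\tilde f(t)-t\bigr)\,d\mu(t)
$$
is a homomorphism to $\mathbb R$. It therefore vanishes on the product of commutators of lifts of the $x_j$, and so that product has a fixed point. Hence $R(x)$ has a fixed point. If $x\in\mathscr X_k$, the product is the translation by $k$, and so $k=0$. ∎

*Proof of Theorem B.* Let $x^0\in R^{-1}(w)$ be non-elementary. Take $U,V,\Phi$ from Theorem A, with $U$ and $V$ open and $U$ consisting of non-elementary tuples. On the open neighbourhood
$$
U'=\{x\in U:\ wR(x)^{-1}\in V\}
$$
of $x^0$, define
$$
r(x)=\Phi\bigl(x,\,wR(x)^{-1}\bigr).
$$
Then $R(r(x))=w$, and $r(x)=x$ whenever $R(x)=w$. Thus $r$ retracts the open set $r^{-1}(U')$ onto $R^{-1}(w)\cap U'$.

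The space $G^{2g}$ is locally homeomorphic to a convex subset of a normed space (Appendix A). By Proposition B.3, it is an ANR, and so is $R^{-1}(w)\cap U'$. Being an ANR is a local property, which proves the first assertion. The others follow from Propositions 5.1 and B.3. ∎

**Remark 5.2.** The local contraction is explicit. Choose lifts of the entries of $x$ close to fixed lifts of those of $x^0$, and take $r\bigl((1-t)x+tx^0\bigr)$, $0\le t\le1$.

### 5.2. Finite domination

The next proposition is a version with parameters of the Lipschitz conjugacy theorem of [3]. We use the standard proof by weighted averaging.

**Proposition 5.3.** *For every $k$, the identity map of $\mathscr X_k$ is homotopic to a map whose image lies in a compact subset of $\mathscr X_k$.*

*Proof.* Let $F$ be the free group on $2g$ generators, with word length $\ell$. Put $\lambda=1/(8g)$ and $c^{-1}=\sum_{v\in F}\lambda^{\ell(v)}<\infty$. For $x\in\mathscr X_k$, define
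$$
\phi_x(t)=c\sum_{v\in F}\lambda^{\ell(v)}\Bigl(\widetilde{v[x]}(t)-\widetilde{v[x]}(0)\Bigr),
$$
where the choice of lifts is immaterial. The series converges uniformly in $x$ and $t\in[0,1]$. Hence $\phi_x$ belongs to $\widetilde G$ and depends continuously on $x$.

For a letter $y$ and an arc $K$, the inequality $\ell(vy)\le\ell(v)+1$ gives
$$
\bigl|\phi_x(y[x](K))\bigr|=c\sum_{v\in F}\lambda^{\ell(v)}\bigl|(vy)[x](K)\bigr|\le\lambda^{-1}\,|\phi_x(K)| .
$$
Thus $\phi_x\,x\,\phi_x^{-1}$ lies in the set $\mathscr Y\subset\mathscr X_k$ of tuples whose entries and their inverses are $8g$-Lipschitz. This set is compact by the Arzelà–Ascoli theorem.

Conjugation by $(1-s)\,\mathrm{id}+s\phi_x$, for $0\le s\le1$, is the required homotopy. ∎

*Proof of Theorem C.* By Theorem B and Proposition B.3, there are a CW complex $\mathscr P$ and maps $a\colon\mathscr X_k\to\mathscr P$ and $b\colon\mathscr P\to\mathscr X_k$ with $ba\simeq\mathrm{id}$. Let $\nu\colon\mathscr X_k\to\mathscr Y$ be the map of Proposition 5.3.

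The compact set $a(\mathscr Y)$ lies in a finite subcomplex $\mathscr P_0$. The map $ba\nu$ is homotopic to the identity and factors through $\mathscr P_0$. Hence $\mathscr P_0$ dominates $\mathscr X_k$.

It follows that the set of path components, the fundamental groups and the total homology of $\mathscr X_k$ are retracts of the corresponding objects for $\mathscr P_0$. A retract of a finitely presented group is finitely presented, and the remaining assertions follow. ∎

### 5.3. Examples

**Example 5.4.** Let $g\geq2$ and $0<|k|\le2g-2$. Theorems B and C apply to all holonomies of flat structures on the circle bundle of Euler number $k$. They apply equally to the rigid components of [10, 14] and to all other components.

**Example 5.5.** Let $w\in G$ have no fixed point. By Proposition 5.1 and Theorem B, the whole fibre $R^{-1}(w)$ is an ANR, for every $g\ge1$. This is the space of flat circle bundles over a surface with one boundary component, with boundary holonomy $w$.

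**Example 5.6.** Let $g\ge2$, and let $f_1,f_2\in G$ preserve no common probability measure. The tuple $(f_1,\mathrm{id},f_2,\mathrm{id},\mathrm{id},\dots,\mathrm{id})$ is a non-elementary point of $\mathscr X_0$. Thus Theorem B also covers a non-empty open part of $\mathscr X_0$.

## Appendix A. Conventions on circle homeomorphisms

**Convention A.1.** The circle is $S^1=\mathbb R/\mathbb Z$. A *closed arc* is a proper closed connected subset with non-empty interior, and $|K|$ denotes the length of an arc $K$. A homeomorphism is *supported in* $K$ if it fixes every point outside $K$. The subgroup of such elements of $G$ is $G_K$.

**Convention A.2.** The group $G$ carries the uniform metric, which makes it a separable topological group. If a sequence in $G$ and the sequence of its inverses are both uniformly Cauchy, then it converges in $G$.

The group $\widetilde G$ consists of the increasing homeomorphisms of $\mathbb R$ which commute with $t\mapsto t+1$. It is a convex subset of $\mathrm{id}+C(S^1,\mathbb R)$, and $\widetilde G\to G$ is a covering map.

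**Convention A.3.** The *letters* are the symbols $X_1^{\pm1},\dots,X_{2g}^{\pm1}$. For a word $v$ in these letters, $v[x]$ is obtained by substituting $x_j$ for $X_j$. Products are compositions, so the rightmost letter acts first.

**Definition A.4.** For $x\in\mathscr X$, the product of commutators of lifts of the $x_j$ to $\widetilde G$ is a translation by an integer, the **Euler number** of $x$. It is independent of the lifts, locally constant, and invariant under conjugation.

## Appendix B. Useful properties of circle actions and of retracts

**Proposition B.1** (see [6, §§5–6]). *Let $\Lambda$ be a subgroup of $G$.*

1. *Suppose that $\Lambda$ has no finite orbit. Then it has a unique minimal non-empty closed invariant set $\mathscr M$, which lies in the closure of every orbit and is either $S^1$ or a Cantor set. Collapsing the closures of the components of $S^1\setminus\mathscr M$ to points gives a map $\pi\colon S^1\to S^1$, with $\pi(\mathscr M)=S^1$, which intertwines the action of $\Lambda$ with a minimal action.*
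2. *(Hölder.) If $\Lambda$ acts freely, then it is abelian.*

**Proposition B.2.** *For every open cover of $S^1$, there are closed arcs $Q_1,\dots,Q_N$, each contained in a member of the cover, and continuous maps $e\mapsto e_i\in G_{Q_i}$ defined near $\mathrm{id}$, such that $e=e_N\cdots e_1$ and all $e_i$ are trivial for $e=\mathrm{id}$.*

*Proof.* Choose $q\ge3$ so that every closed arc of length $1/q$ lies in a member of the cover, and put $t_i=i/q$. Let $e$ be at distance less than $1/(2q)$ from the identity.

Let $f_i$ be the homeomorphism supported in $[t_i-\frac1{2q},\,t_i+\frac1{2q}]$ which is affine on both halves of this arc and sends $t_i$ to $e(t_i)$. Put $f=f_1\cdots f_q$. Then $f^{-1}e$ fixes every $t_i$. It is therefore the product of its restrictions to the arcs $[t_i,t_{i+1}]$, each extended by the identity. Together with the $f_i$, these are the required factors. ∎

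**Proposition B.3** ([4, 8, 16]). *For separable metrisable spaces, the following statements hold.*

1. *Convex subsets of normed spaces are ANRs.*
2. *Open subsets and retracts of ANRs are ANRs.*
3. *A space covered by open subsets which are ANRs is an ANR.*
4. *Every ANR is locally contractible and has the homotopy type of a CW complex.*

## References

[1] R. D. Anderson, *The algebraic simplicity of certain groups of homeomorphisms*, Amer. J. Math. **80** (1958).

[2] D. Calegari and A. Walker, *Ziggurats and rotation numbers*, J. Mod. Dyn. **5** (2011).

[3] B. Deroin, V. Kleptsyn and A. Navas, *Sur la dynamique unidimensionnelle en régularité intermédiaire*, Acta Math. **199** (2007).

[4] J. Dugundji, *An extension of Tietze's theorem*, Pacific J. Math. **1** (1951).

[5] D. Eisenbud, U. Hirsch and W. Neumann, *Transverse foliations of Seifert bundles and self homeomorphism of the circle*, Comment. Math. Helv. **56** (1981).

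[6] É. Ghys, *Groups acting on the circle*, Enseign. Math. **47** (2001).

[7] W. M. Goldman, *Topological components of spaces of representations*, Invent. Math. **93** (1988).

[8] O. Hanner, *Some theorems on absolute neighborhood retracts*, Ark. Mat. **1** (1951).

[9] T. Li, *Laminar branched surfaces in 3-manifolds*, Geom. Topol. **6** (2002).

[10] K. Mann, *Spaces of surface group representations*, Invent. Math. **201** (2015).

[11] K. Mann, *Rigidity and flexibility of group actions on the circle*, in: Handbook of Group Actions, Vol. IV, International Press, 2018.

[12] K. Mann and M. Wolff, *Rigidity and geometricity for surface group actions on the circle*, Geom. Topol. **28** (2024).

[13] J. N. Mather, *The vanishing of the homology of certain groups of homeomorphisms*, Topology **10** (1971).

[14] S. Matsumoto, *Some remarks on foliated $S^1$ bundles*, Invent. Math. **90** (1987).

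[15] J. Milnor, *On the existence of a connection with curvature zero*, Comment. Math. Helv. **32** (1958).

[16] J. Milnor, *On spaces having the homotopy type of a CW-complex*, Trans. Amer. Math. Soc. **90** (1959).

[17] R. Sacksteder, *Foliations and pseudogroups*, Amer. J. Math. **87** (1965).

[18] J. W. Wood, *Bundles with totally disconnected structure group*, Comment. Math. Helv. **46** (1971).
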